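\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathsf K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pa}{\parallel}
\newcommand{\nm}[1]{\textit{\textbf{#1}}}

\title[Granular gases under gravity]{Steady states of the inelastic Boltzmann equation under gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Boltzmann equation for inelastic hard spheres, confined by gravity above a thermal wall, has a continuous steady state for every mass and every restitution coefficient in $[0,1)$. At high altitude the temperature of such a state tends to the wall temperature from below, at an explicit rate. For large mass, a dense cold layer floats above a hotter and more dilute gas. The main estimate is a one-sided Povzner inequality, which takes the place of the $H$-theorem.
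\end{abstract}

\maketitle

\section{Introduction}

A layer of grains on a rapidly vibrating plate behaves like a gas. Collisions dissipate kinetic energy, the plate supplies it, and gravity keeps the grains from escaping. For vibrations of high frequency and small amplitude, the plate is commonly replaced by a \nm{thermal wall}, which re-emits the grains with a Maxwellian law \cite{RS}. In the dilute regime, a steady state that depends only on the height $z\ge0$ is described by a distribution $f(z,v)\ge0$, $v\in\R^3$, satisfying
\begin{gather}
v_3\,\partial_zf-\partial_{v_3}f=\Q(f,f),\label{be}\\
f(0,v)=\frac{J}{2\pi}\,e^{-|v|^2/2}\quad\text{for }v_3>0,\qquad J=\int_{v_3<0}|v_3|f(0,v)\dd v.\label{bc}
\end{gather}
Here $\Q$ is the collision operator for inelastic hard spheres, and gravity and the wall temperature have been scaled to one. Two parameters remain: the restitution coefficient $\alpha\in[0,1)$ and the mass
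\[
M=\int_0^\infty\!\!\int_{\R^3}f\dd v\dd z .
\]
For grains of diameter $d$, the number $M$ is $\pi d^2$ times the number of grains per unit area of the wall.

Physicists have studied this system in detail, and two features distinguish it from a molecular atmosphere. The first is \nm{temperature inversion}: far from the plate, which is the only source of energy, the temperature increases with height. This is seen in simulations \cite{HBH} and in experiments \cite{WHP,Huan}. It has been explained within granular hydrodynamics \cite{BRM,RS}. The argument of \cite{RS} predicts linear growth of the temperature, up to the height where the gas becomes too rarefied for hydrodynamics to apply. The second feature is \nm{density inversion}: when there are enough grains, the density is largest at some distance above the plate \cite{BRM,MPB}.

The mathematical theory of driven granular gases is mostly spatially homogeneous; see the survey \cite{Vi}. For hard spheres, steady states have been constructed for diffusive heating \cite{GPV}, for the drift that arises in self-similar variables \cite{MM}, and for a bath of particles \cite{BCL}. The inhomogeneous results we know of concern data near vacuum \cite{Al}, nearly elastic gases near a homogeneous state \cite{Tr,ALT}, or models with one-dimensional velocities \cite{BP,JR}. For elastic collisions, steady solutions of boundary value problems exist near equilibrium \cite{EGKM} and, in a slab, for large data \cite{AN}. The large-data theory gets its compactness from the entropy production, which has no sign when $\alpha<1$. As far as we know, the existence of a solution of \eqref{be}--\eqref{bc} with prescribed mass has remained open.

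We solve this problem \nm{for all $M>0$ and all $\alpha\in[0,1)$}. The solution is positive, continuous and bounded by a multiple of $e^{-z-|v|^2/2}$ (Theorem \ref{main}). We then prove both inversions for every steady state in the class of Definition \ref{def}. The density $\rho$ and the temperature $\Theta$ satisfy
\[
\rho(z)\sim\sqrt{2\pi}\,Je^{-M}e^{-z},\qquad \Theta(z)=1-\frac{M}{3z}+o\Big(\frac1z\Big)\qquad(z\to\infty)
\]
(Theorem \ref{high}). So the temperature does rise at high altitude, but it saturates at the wall temperature, and the first correction does not depend on $\alpha$. When $M(1-\alpha^2)^4$ is large, $\rho$ has an interior local maximum and $\Theta$ has an interior local minimum (Theorem \ref{dense}). We do not address uniqueness or stability; in simulations, horizontally uniform states can give way to convection \cite{RRC}.

As in the homogeneous theory \cite{GPV,MM,BCL}, we combine Povzner inequalities, a sublinear bound on the gain operator and a topological fixed point theorem. The new difficulty is concentration in space. The conservation laws determine the pressure and the mass, but they allow a cold layer with velocities of order $\varepsilon$, thickness $\varepsilon^2$ and density $\varepsilon^{-2}$. To exclude it we use the test function
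\[
(v_3)_+^s-2(v_3)_-^s,\qquad 0<s<1 .
\]
Its flux is positive and gravity decreases it. Because of the factor $2$, collisions with a large relative speed also decrease it on average. This yields a linear differential inequality in $z$ whose coefficient is $\rho(z)$, so that Gronwall's lemma requires only that the mass be finite.

Section 2 describes the model and the fixed point principle. Section 3 contains three estimates on the gain operator. In Section 4 we bound the moments of a steady state and then the state itself. Existence is proved in Section 5, and the two inversions in Section 6.

\section{Preliminaries}

We write $\Omega=[0,\infty)\times\R^3$, $v=(v_\pa,v_3)$, $x_\pm=\max(\pm x,0)$ and
\[
E=\tfrac12|v|^2,\qquad H=z+E,\qquad h=z+\tfrac12v_3^2 .
\]
The average over $\sigma\in\Sp$ is denoted by $\langle\cdot\rangle$. We often use the fact that each coordinate of $\sigma$ is uniformly distributed on $[-1,1]$. A function is \emph{axisymmetric} if it depends on $v_\pa$ only through $|v_\pa|$. For $\beta>0$, $\X_\beta$ is the Banach space of continuous axisymmetric functions on $\Omega$ with
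\[
\|f\|_\beta=\sup_\Omega e^{\beta H}|f|<\infty .
\]
We also record the elementary bound
\begin{equation}\label{conv}
\sup_{z\ge0}\int_0^\infty|z-y|^{-a}(1+y)^{-b}\dd y<\infty\qquad\text{if }0\le a<1,\quad a+b>1 .
\end{equation}

\subsection{The collision operator}
Put $\zeta=\frac{1+\alpha}2\in[\frac12,1)$ and $q=v-v_*$. A collision turns $v,v_*$ into
\[
v'=v-\frac\zeta2(q-|q|\sigma),\qquad v_*'=v_*+\frac\zeta2(q-|q|\sigma).
\]
Momentum is conserved, and the energy lost is
\begin{equation}\label{loss}
D=E+E_*-E'-E_*'=\frac{1-\alpha^2}{8}\,|q|\,(|q|-q\cdot\sigma).
\end{equation}
We have $\Q(f,f)=\Q^+(f,f)-\nu_ff$, where $\nu_f(v)=\int|q|f(v_*)\dd v_*$ and
\begin{equation}\label{weakQ}
\int\Q^+(F,G)\,\varphi\dd v=\iint|q|\,\langle\varphi(v')\rangle\,F(v)G(v_*)\dd v\dd v_* .
\end{equation}
Recall the classical identity $|q|\langle\varphi(\frac{q-|q|\sigma}2)\rangle=\frac1{2\pi}\int_{\Sp}|q\cdot\omega|\,\varphi((q\cdot\omega)\omega)\dd\omega$. For fixed $v_*$ and $\omega$, the map $v\mapsto v-\zeta(q\cdot\omega)\omega$ has Jacobian $1-\zeta$ and multiplies $q\cdot\omega$ by $1-\zeta$. With $\lambda=\zeta/(1-\zeta)$ and $c_\alpha=(2\pi)^{-1}(1-\zeta)^{-2}$, we obtain the pointwise formulas
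\begin{align}
\Q^+(F,G)(v)&=c_\alpha\iint|q\cdot\omega|\,F\big(v+\lambda(q\cdot\omega)\omega\big)\,G(v_*)\dd\omega\dd v_*\label{om}\\
&=2\pi c_\alpha\int|q|\,\Big\langle F\Big(v+\frac\lambda2(q-|q|\sigma)\Big)\Big\rangle\,G(v_*)\dd v_* .\label{sig}
\end{align}

\subsection{Steady states: definition and strategy}
The quantities $v_\pa$, $h$ and $H$ are constant along a free flight. The integral of a function $S$ along the flight that leaves the wall and ends at $(z,v)$ is
\[
\T S(z,v)=\int_{v_3}^{\sqrt{2h}}S\big(h-\tfrac12w^2,\,v_\pa,\,w\big)\dd w .
\]
Taking the height as the variable of integration, we find
\begin{equation}\label{Tb}
\T\big[(1+z)^{-2}\big]\le2\int_0^h\frac{(1+y)^{-2}}{\sqrt{2(h-y)}}\dd y\le C(1+h)^{-1/2}.
\end{equation}
For $0\le F\in\X_\beta$ we set
\[
N_F=\T\nu_F,\qquad \W(F)=\frac1{2\pi}e^{-H-N_F},\qquad \G(F)=e^{-N_F}\,\T\big(e^{N_F}\Q^+(F,F)\big).
\]
These functions are continuous and axisymmetric. Since $N_F$ is nondecreasing along each flight,
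\begin{equation}\label{drop}
0\le\G(F)\le\T\Q^+(F,F).
\end{equation}

\begin{defi}\label{def}
A steady state is a function $f\ge0$ that belongs to $\X_\beta$ for some $\beta>0$ and satisfies, for some constant $J\ge0$,
\begin{equation}\label{mild}
f=J\,\W(f)+\G(f)\qquad\text{on }\Omega .
\end{equation}
\end{defi}

A steady state is $C^1$ along free flights. It solves \eqref{be} along them, hence in the sense of distributions, and it satisfies the first equality in \eqref{bc}. The second equality is automatic (Lemma \ref{bal}). If $\varphi\in C^1(\Omega)$ and its gradient grow at most polynomially, then
\begin{equation}\label{weak}
\frac{\mathrm d}{\mathrm dz}\int v_3\varphi f\dd v=\int(v_3\partial_z\varphi-\partial_{v_3}\varphi)f\dd v+\int\Q(f,f)\varphi\dd v .
\end{equation}
We shall bound all steady states of mass at most $M$, and then increase the mass from $0$ to $M$ by means of the following standard lemma.

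\begin{lemma}[\nm{Continuation principle}]\label{LS}
Let $\mathcal C$ be a closed convex cone in a Banach space. Let $\Phi:[0,1]\times\mathcal C\to\mathcal C$ be continuous and map bounded sets to relatively compact sets. Assume that
\begin{enumerate}
\item[i)] the fixed points of the maps $\Phi(t,\cdot)$, $0\le t\le1$, form a bounded set;
\item[ii)] $0$ is the only fixed point of $\Phi(0,\cdot)$, and $\|\Phi(0,F)\|\le C\|F\|^2$.
\end{enumerate}
Then $\Phi(1,\cdot)$ has a fixed point.
\end{lemma}

\begin{proof}
We use the fixed point index relative to $\mathcal C$ \cite[Section 11]{Am}. By homotopy and excision, the index of $\Phi(1,\cdot)$ on a large ball equals that of $\Phi(0,\cdot)$ on a small ball. The homotopy $s\,\Phi(0,\cdot)$, $0\le s\le1$, shows that the latter is $1$.
\end{proof}

\section{Estimates on the gain operator}

The first estimate uses $\alpha<1$ in an essential way. It gains a power of $|v|$, and it needs a weaker Gaussian weight on the second argument than on the first.

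\begin{propo}[\nm{Gaussian estimate}]\label{gauss}
There are $\kappa\in(0,1)$ and $C$, depending only on $\alpha$, such that for all $\beta>0$ and $G\ge0$,
\begin{equation}\label{g1}
\Q^+(e^{-\beta E},G)(v)\le\frac{C\,e^{-\beta E}}{\sqrt\beta+\beta|v|}\int G(v_*)\,e^{\kappa\beta E_*}\dd v_* .
\end{equation}
Consequently, if $0\le F\in\X_a$, $0\le G\in\X_\beta$ and $\kappa a<\beta$, then with $C'=C'(\alpha,a,\beta)$,
\begin{equation}\label{g2}
e^{aH}\Q^+(F,G)\le C'\|F\|_a\|G\|_\beta\,\frac{e^{-\beta z}}{1+|v|},\qquad
e^{aH}\,\T\Q^+(F,G)\le\frac{C'\|F\|_a\|G\|_\beta}{\sqrt{(1+H)(1+h)}} .
\end{equation}
\end{propo}

\begin{proof}
Fix $\frac\lambda{2+\lambda}<\kappa_1<\kappa<1$ and put $t=q\cdot\omega$. Then
\begin{equation}\label{quad}
|v+\lambda t\omega|^2-|v|^2=2\lambda t\,v_*\cdot\omega+\lambda(2+\lambda)t^2\ge ct^2-\kappa_1|v_*|^2 ,
\end{equation}
where $c=\lambda(2+\lambda)-\lambda^2/\kappa_1>0$. Moreover,
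\[
\int_{\Sp}|t|e^{-c\beta t^2/2}\dd\omega=\frac{2\pi}{|q|}\int_{-|q|}^{|q|}|t|e^{-c\beta t^2/2}\dd t\le\frac{C\beta^{-1/2}}{1+\sqrt\beta|q|}\le C\beta^{-1/2}\,\frac{1+\sqrt\beta|v_*|}{1+\sqrt\beta|v|}.
\]
Insert these bounds in \eqref{om} and use $1+\sqrt\beta|v_*|\le Ce^{(\kappa-\kappa_1)\beta E_*}$. This gives \eqref{g1}, and hence the first bound in \eqref{g2}. The second follows from \eqref{Tb}, because $e^{-\beta z}(1+|v|)^{-1}\le C(1+H)^{-1/2}(1+z)^{-2}$.
\end{proof}

\begin{propo}[\nm{Sublinear $L^\infty$ estimate}]\label{sub}
If $F\ge0$ is continuous and axisymmetric on $\R^3$, then
\[
\|\Q^+(F,F)\|_{L^\infty}\le C(\alpha)\,\|F\|_{L^\infty}^{3/4}\Big(\int(1+|v|)F\dd v\Big)^{5/4}.
\]
\end{propo}

\begin{proof}
We first bound the average of $F$ over the sphere $u=c+r\sigma$, where $c_\pa\ne0$. We may assume that $c_\pa=(|c_\pa|,0)$. Then
\[
u_3=c_3+r\sigma_3,\qquad|u_\pa|^2=|c_\pa|^2+r^2(1-\sigma_3^2)+2r|c_\pa|\sigma_1 .
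\]
The map $(\sigma_1,\sigma_3)\mapsto(|u_\pa|^2,u_3)$ is injective, with Jacobian $2r^2|c_\pa|$. On each hemisphere $\pm\sigma_2>0$ we have $\mathrm d\sigma=\mathrm d\sigma_1\mathrm d\sigma_3/|\sigma_2|$, and $\|F\|_{L^1}=\pi\iint F\dd(|u_\pa|^2)\dd u_3$. Separating $|\sigma_2|\le\delta$ from $|\sigma_2|>\delta$, we get
\[
\langle F(c+r\sigma)\rangle\le\delta\|F\|_{L^\infty}+\frac{\|F\|_{L^1}}{\delta r^2|c_\pa|}.
\]
Optimize in $\delta>0$ and use \eqref{sig}, where $c=v+\lambda q/2$ and $r=\lambda|q|/2$. With $a=(1+2/\lambda)v_\pa$, this gives
\[
\Q^+(F,F)(v)\le C\|F\|_{L^\infty}^{1/2}\|F\|_{L^1}^{1/2}\int F(u)\,|u_\pa-a|^{-1/2}\dd u .
\]
Let $g(u_3)=\int F\dd u_\pa$. The integral over $u_\pa$ is at most $C\varepsilon^{3/2}\|F\|_{L^\infty}+\varepsilon^{-1/2}g$ for every $\varepsilon>0$, hence at most $C\|F\|_{L^\infty}^{1/4}g^{3/4}$. Finally, H\"older's inequality gives $\int g^{3/4}\dd u_3\le C(\int(1+|u_3|)g\dd u_3)^{3/4}$.
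\end{proof}

The last estimate is a form of the smoothing property of the gain operator found by Lions \cite{Li}. The approach through the Radon transform is due to Wennberg \cite{We}; see \cite{MM} for inelastic collisions.

\begin{propo}[\nm{Equicontinuity}]\label{equi}
Fix $\beta>0$. The functions $\Q^+(F,G)$, where $F,G$ are continuous and $0\le F,G\le e^{-\beta E}$, are equicontinuous on compact subsets of $\R^3$.
\end{propo}

\begin{proof}
Let $\mathcal RG(\omega,y)$ be the integral of $G$ over the plane $\{u\cdot\omega=y\}$. By \eqref{om},
\begin{equation}\label{radon}
\Q^+(F,G)(v)=c_\alpha\int_{\Sp}\int_\R|t|\,F(v+\lambda t\omega)\,\mathcal RG(\omega,v\cdot\omega-t)\dd t\dd\omega .
\end{equation}
The Fourier transform of $\mathcal RG$ in $y$ is $\widehat G(r\omega)$. The functions $\widehat G$ are uniformly bounded and uniformly Lipschitz, and $\iint_{|r|>L}|\widehat G(r\omega)|^2\dd r\dd\omega\le2L^{-2}\|\widehat G\|_{L^2}^2$. So the functions $\mathcal RG$ form a relatively compact subset of $L^2(\Sp\times\R)$. Given $\varepsilon>0$, they all lie within $\varepsilon$ of a finite set of functions $g\in C_c(\Sp\times\R)$.

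Let $v$ range over a compact set. By the Cauchy--Schwarz inequality, replacing $\mathcal RG$ by the nearest $g$ changes \eqref{radon} by at most $C\varepsilon$. The substitution $u=v+\lambda t\omega$ turns the new expression into $\int F(u)k_g(v,u)\dd u$, where $k_g$ is continuous for $u\neq v$ and $|k_g|\le C_g|u-v|^{-1}$. The map $v\mapsto k_g(v,\cdot)$ is therefore continuous into $L^1(e^{-\beta|u|^2/2}\mathrm du)$. This gives a modulus of continuity independent of $F$. Since $\varepsilon$ is arbitrary, the claim follows.
\end{proof}

\section{A priori estimates for steady states}

In this section $f$ is a steady state of mass $M\le M_0$. Unless stated otherwise, constants depend only on $\alpha$, on $M_0$ and on the exponents involved. They do not depend on the $\beta$ of Definition \ref{def}, which only ensures that all the quantities below are finite. We put
\[
\rho(z)=\int f\dd v,\qquad m(z)=\int_z^\infty\rho\dd y,\qquad Y_r(z)=\iint|q|^rf(z,v)f(z,v_*)\dd v\dd v_* .
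\]
By H\"older's inequality,
\begin{equation}\label{Yint}
Y_{\eta r}\le Y_r^{\,\eta}\,\rho^{2(1-\eta)}\qquad(0<\eta<1).
\end{equation}

\subsection{Balance of mass, momentum and energy}

\begin{lemma}\label{bal}
Both equalities in \eqref{bc} hold, and
\begin{equation}\label{b1}
\int vf\dd v=0,\qquad\int v_3^2f\dd v=m(z),\qquad\frac M4\le J\le M,\qquad\int_0^\infty Y_3\dd z\le\frac{32M}{1-\alpha^2}.
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{weak} with $\varphi=1$ and $\varphi=v_3$, and integrate from $z$ to $\infty$. Together with axisymmetry, this gives the first two identities. The wall emits the mass flux $J$, so the vanishing of $\int v_3f(0,v)\dd v$ is the second equality in \eqref{bc}.

The wall emits the energy flux $2J$. Hence the choice $\varphi=H$ and \eqref{loss} give
\[
\int_{v_3<0}|v_3|Ef(0,v)\dd v+\frac{1-\alpha^2}{16}\int_0^\infty Y_3\dd z=2J .
\]
By the Cauchy--Schwarz inequality, $\int_{v_3<0}v_3^2f(0,v)\dd v\le(J\cdot4J)^{1/2}=2J$. Since
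\[
M=m(0)=\sqrt{\pi/2}\,J+\int_{v_3<0}v_3^2f(0,v)\dd v,
\]
we get $J\le M\le4J$, and the bound on $Y_3$ follows.
\end{proof}

Because the mean velocity vanishes, Jensen's inequality gives
\begin{equation}\label{jen}
\nu_f(z,v)\ge\rho(z)|v|,\qquad Y_r\ge\rho\int|v|^rf\dd v\quad(r\ge1).
\end{equation}

\subsection{A one-sided Povzner inequality}
For $0<s<1$, let
\[
\varphi_s(w)=w_+^s-2w_-^s,\qquad B_s(z)=\int v_3\,\varphi_s(v_3)f\dd v .
\]
Thus $B_s$ lies between $\int|v_3|^{1+s}f\dd v$ and twice this integral. Since $|v_3|^{1+s}\le|v_3|+v_3^2$, Lemma \ref{bal} gives $B_s(0)\le6M$.

\begin{propo}[\nm{One-sided Povzner inequality}]\label{pov}
There is a constant $C_s$, depending only on $s$, such that for $0\le a\le b$,
\begin{equation}\label{p1}
B_s(b)+\int_a^b\Big(s\int|v_3|^{s-1}f\dd v+\frac1{32}Y_{1+s}\Big)\dd z\le B_s(a)\,e^{C_s(m(a)-m(b))}.
\end{equation}
Moreover,
\begin{equation}\label{p2}
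\int_0^\infty(1+z)^{1/3}\,Y_{3/2}(z)\dd z\le C .
\end{equation}
\end{propo}

\begin{proof}
Let $\ell=\max(|v_3|,|v_{*3}|)$. We have $v_3'=c+\frac\zeta2|q|\sigma_3$, where $c=(1-\frac\zeta2)v_3+\frac\zeta2v_{*3}$ satisfies $|c|\le\ell$. Also
\[
|\varphi_s(x)-\varphi_s(y)|\le3|x-y|^s,\qquad\langle\varphi_s(r\sigma_3)\rangle=-\frac{r^s}{2(1+s)}\quad(r\ge0).
\]
Since $\zeta\ge\frac12$, it follows that
\[
\langle\varphi_s(v_3')\rangle-\varphi_s(v_3)\le-\tfrac1{16}|q|^s+5\ell^s .
\]
Multiply by $|q|$ and distinguish the cases $|q|^s\ge160\,\ell^s$ and $|q|^s<160\,\ell^s$. In both cases the product is at most $-\frac1{32}|q|^{1+s}+5\cdot160^{1/s}\ell^{1+s}$. By \eqref{weakQ},
\[
\int\Q(f,f)\varphi_s(v_3)\dd v\le-\tfrac1{32}Y_{1+s}+C_s\,\rho B_s .
\]
Identity \eqref{weak} extends to $\varphi=\varphi_s(v_3)$ by mollification, because $\varphi_s'$ is locally integrable and $f$ is bounded by a Gaussian. As $\varphi_s'(w)\ge s|w|^{s-1}$, we obtain
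\[
B_s'+s\int|v_3|^{s-1}f\dd v+\tfrac1{32}Y_{1+s}\le C_s\,\rho B_s .
\]
Gronwall's lemma gives \eqref{p1}.

Now take $s=\frac12$. The choice $a=0$ gives $\int_0^\infty Y_{3/2}\dd z\le C$. By the Cauchy--Schwarz inequality and \eqref{jen}, $B_{1/2}^2\le4Y_3$. So for each $Z\ge1$, \eqref{b1} provides $a\in[Z/2,Z]$ with $B_{1/2}(a)\le CZ^{-1/2}$. Then \eqref{p1} gives $\int_Z^\infty Y_{3/2}\dd z\le CZ^{-1/2}$. Summing over dyadic $Z$ proves \eqref{p2}.
\end{proof}

\subsection{Bounds on the moments}
We now estimate
\[
\K_p=\sup_{z\ge0}\int(1+H)^pf(z,v)\dd v .
\]
These quantities also control the decay in $z$, since
\begin{equation}\label{dec}
\int(1+H)^jf\dd v\le\K_p\,(1+z)^{j-p}\qquad(0\le j\le p).
\end{equation}

\begin{lemma}\label{ker}
For $p\ge1$ and $0<\theta<\frac12$,
\[
\K_p\le C+C\sup_{z\ge0}\int_0^\infty|z-y|^{-\theta/2}\Big((1+y)^p\,Y_\theta(y)+Y_{2p+\theta}(y)\Big)\dd y .
\]
\end{lemma}

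\begin{proof}
Let $S\ge0$. In the integral $\int\T S(z,v)\dd v$, fix $u=(v_\pa,w)$ and replace $v_3$ by $y=z+\frac12(v_3^2-w^2)$. This substitution is at most two-to-one, so
\begin{equation}\label{Tint}
\int\T S(z,v)\dd v\le2\int_0^\infty\!\!\int S(y,u)\,\big|u_3^2-2(z-y)\big|^{-1/2}\dd u\dd y .
\end{equation}
For given $v$ and $v_*$, the component $v_3'$ is uniformly distributed on an interval $I$ of length $\zeta|q|$. The functions $|x^2\pm1|^{-1/2}$ belong to $L^{1/(1-\theta)}(\R)$. By scaling and H\"older's inequality, for $d\ne0$,
\begin{equation}\label{arch}
|q|\,\big\langle|(v_3')^2-d|^{-1/2}\big\rangle=\frac1\zeta\int_I|w^2-d|^{-1/2}\dd w\le C|q|^\theta|d|^{-\theta/2}.
\end{equation}
By \eqref{drop} and \eqref{mild}, $(1+H)^pf\le C(1+H)^pe^{-H}+\T S$ with $S=(1+H)^p\Q^+(f,f)$. We apply \eqref{Tint}, \eqref{weakQ} and \eqref{arch}, using $E'\le E+E_*$. It remains to note that
\[
|q|^\theta(1+y+E+E_*)^p\le C\big((1+y)^p|q|^\theta+|v|^{2p+\theta}+|v_*|^{2p+\theta}\big)
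\]
and to use \eqref{jen}.
\end{proof}

We also need an inequality of the usual Povzner type; compare \cite{GPV,BGP}.

\begin{lemma}\label{pov2}
For $k\ge1$,
\[
\int_0^\infty Y_{2k+1}\dd z\le C+C\int_0^\infty\Big(\int Hf\dd v\Big)\Big(\int H^{k-1/2}f\dd v\Big)\dd z .
\]
\end{lemma}

\begin{proof}
By the convexity and superadditivity of $x\mapsto x^k$,
\[
(z+E')^k+(z+E_*')^k\le z^k+(z+E+E_*-D)^k\le z^k+(z+E+E_*)^k-D^k .
\]
Suppose by symmetry that $E_*\le E$. Then $(z+E+E_*)^k-(z+E)^k\le kE_*(2H)^{k-1}$ and $|q|\le CH^{1/2}$. Also $z^k\le(z+E_*)^k$, and $\langle D^k\rangle=c|q|^{2k}$ with $c>0$ by \eqref{loss}. The symmetrized form of \eqref{weakQ} therefore gives
\[
\int\Q(f,f)H^k\dd v\le-\frac c2\,Y_{2k+1}+C\Big(\int Hf\dd v\Big)\Big(\int H^{k-1/2}f\dd v\Big).
\]
By \eqref{weak}, the integral in $z$ of the left side equals $-\int v_3H^kf(0,v)\dd v$, which is at least $-CJ$.
\end{proof}

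\begin{propo}[\nm{Moments of all orders}]\label{mom}
For every $p\ge0$, $\K_p\le C$.
\end{propo}

\begin{proof}
\textit{Step 1: the case $p=\frac98$.} Write $\K=\K_{9/8}$, so that $\rho(y)\le\K(1+y)^{-9/8}$. We use Lemma \ref{ker} with $\theta=\frac14$. By \eqref{Yint}, $Y_{1/4}\le Y_{3/2}^{1/6}\rho^{5/3}$. Writing $\rho^{5/3}=\rho^{35/36}\rho^{25/36}$ and bounding the first factor, we get
\begin{multline*}
|z-y|^{-1/8}(1+y)^{9/8}\,Y_{1/4}\le\K^{35/36}\,|z-y|^{-1/8}(1+y)^{1/32}\,Y_{3/2}^{1/6}\rho^{25/36}\\
=\K^{35/36}\Big[(1+y)^{1/3}Y_{3/2}\Big]^{1/6}\rho^{25/36}\Big[|z-y|^{-9/10}(1+y)^{-7/40}\Big]^{5/36}.
\end{multline*}
The exponents $\frac16$, $\frac{25}{36}$ and $\frac5{36}$ add up to one. By H\"older's inequality, \eqref{p2} and \eqref{conv}, the integral in $y$ is at most $C\K^{35/36}$. For the other term in Lemma \ref{ker}, \eqref{Yint}, \eqref{b1} and \eqref{conv} give
\[
\int_0^\infty|z-y|^{-1/8}\,Y_{5/2}\dd y\le\Big(\int_0^\infty Y_3\dd y\Big)^{5/6}\Big(\int_0^\infty|z-y|^{-3/4}\rho^2\dd y\Big)^{1/6}\le C\K^{1/3}.
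\]
Thus $\K\le C(1+\K^{35/36}+\K^{1/3})$. Since $\K$ is finite, $\K\le C$.

\textit{Step 2: induction.} Assume that $\K_p\le C$ for some $p\ge\frac98$. Put $p'=p+\frac1{10}$ and $k=\max(1,p-\frac13)$. We claim that $\int_0^\infty Y_{2k+1}\dd z\le C$. If $k=1$, this is \eqref{b1}. Otherwise $p>\frac43$, and by \eqref{dec} the integrand on the right in Lemma \ref{pov2} is at most $C(1+z)^{1/6-p}$, which is integrable.

We have $2p'<2k+1$. Choose $\theta\in(0,\frac12)$ so small that $\eta=\frac{2p'+\theta}{2k+1}$ satisfies $\theta<2(1-\eta)$. By \eqref{Yint} and \eqref{conv},
\[
\int_0^\infty|z-y|^{-\theta/2}\,Y_{2p'+\theta}\dd y\le\Big(\int_0^\infty Y_{2k+1}\dd y\Big)^{\eta}\Big(\int_0^\infty|z-y|^{-\frac\theta{2(1-\eta)}}\rho^2\dd y\Big)^{1-\eta}\le C .
\]
By \eqref{dec}, $(1+y)^{p'}Y_\theta\le C(1+y)^{p'-2p+\theta/2}$, and \eqref{conv} applies to this term because $2p-p'>1$. Lemma \ref{ker} now gives $\K_{p'}\le C$.
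\end{proof}

\subsection{Pointwise bounds}
The next proof uses a comparison argument, as in \cite{GPV2}, and a continuity argument in the exponent of the weight, of the kind used in \cite{EHL,ACGM}.

\begin{propo}[\nm{Maxwellian upper bound}]\label{max}
We have $f\le Ce^{-H}$ on $\Omega$.
\end{propo}

\begin{proof}
\textit{Step 1: the $L^\infty$ bound.} By Propositions \ref{sub} and \ref{mom}, $\Q^+(f,f)\le C\|f\|_{L^\infty}^{3/4}(1+z)^{-2}$. By \eqref{Tb}--\eqref{mild}, $\|f\|_{L^\infty}\le C+C\|f\|_{L^\infty}^{3/4}$. Hence $\|f\|_{L^\infty}\le C$.

\textit{Step 2: if $0<\beta<1$ and $\|f\|_\beta\le A$, then $\|f\|_1\le C(A,\beta)$.} Let $b=\min(1,\beta/\sqrt\kappa)$. By \eqref{g2}, there is $L=L(A,\beta)>0$ such that
\[
\T\Q^+(e^{-aH},f)\le\tfrac12e^{-aH}\qquad\text{for }H\ge L,\quad a\in\{\beta,b\}.
\]
Put $A'=\max(J,Ae^L)$. We claim that $f\le A'e^{-bH}+2^{-n}Ae^{-\beta H}$ for all $n\ge0$. This is clear for $n=0$, and for all $n$ on the set $H\le L$. On the set $H\ge L$, the induction step follows from $f\le\frac J{2\pi}e^{-H}+\T\Q^+(f,f)$, by inserting the bound in the first argument of $\Q^+$. Hence $\|f\|_b\le A'$. Finitely many repetitions reach the exponent $1$.

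\textit{Step 3: a uniform bound for one exponent.} Let $X(\beta)=\sup_\Omega e^{\beta H}f$. By Definition \ref{def} and Step 2, $X$ is finite on $[0,1]$. It is convex and nondecreasing, hence continuous on $[0,1)$.

Let $0<\beta<1$, write $X=X(\beta)$, and fix $\vartheta\in(\kappa,1)$. Proposition \ref{mom} gives $\int_{\beta E>1}f\dd v\le C_n\beta^n(1+z)^{-n}$ for every $n$. By H\"older's inequality, with $n$ large,
\[
\int_{\beta E>1}fe^{\kappa\beta E}\dd v\le X^\vartheta\Big(\int_{\beta E>1}f\dd v\Big)^{1-\vartheta}\Big(\int e^{-(1-\kappa/\vartheta)\beta E}\dd v\Big)^{\vartheta}\le\frac{C\beta(1+X)}{(1+z)^2}.
\]
The integral over $\beta E\le1$ is at most $e\rho$. So \eqref{g1} yields
\[
e^{\beta H}\Q^+(f,f)\le CX\Big(\frac{\rho}{\sqrt\beta+\beta|v|}+\frac{\sqrt\beta\,(1+X)}{(1+z)^2}\Big).
\]
Suppose that $\beta H\ge L\ge1$. If $\beta|v|^2\ge L$, the first term in the parentheses is at most $\nu_f/L$, by \eqref{jen}. Otherwise $z\ge1/(2\beta)$, and this term is at most $C\sqrt\beta(1+z)^{-2}$, because $\rho\le C(1+z)^{-3}$. We can therefore fix $L$, independent of $\beta$, such that
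\[
e^{\beta H}\Q^+(f,f)\le\tfrac12X\nu_f+C\sqrt\beta\,X(1+X)(1+z)^{-2}\qquad\text{for }\beta H\ge L .
\]
Since $e^{-N_f}\T(e^{N_f}\nu_f)=1-e^{-N_f}\le1$, \eqref{mild} and \eqref{Tb} give $e^{\beta H}f\le J+\frac12X+C\sqrt\beta X(1+X)$ on this set. On its complement, $e^{\beta H}f\le e^L\|f\|_{L^\infty}$. Thus there is a constant $C_1\ge X(0)$ such that
\[
X(\beta)\le C_1\Big(1+\sqrt\beta\,X(\beta)\big(1+X(\beta)\big)\Big).
\]
Choose $\beta_0\in(0,1)$ with $2C_1(1+2C_1)\sqrt{\beta_0}<1$. Then $X$ does not take the value $2C_1$ on $[0,\beta_0]$, so $X(\beta_0)<2C_1$ by continuity. Step 2, with $\beta=\beta_0$ and $A=2C_1$, completes the proof.
\end{proof}

\section{Existence of a steady state}

\begin{theo}[\nm{Existence for every mass and restitution coefficient}]\label{main}
For every $\alpha\in[0,1)$ and every $M>0$, problem \eqref{be}--\eqref{bc} has a continuous axisymmetric solution $f$ of mass $M$, in the sense of Definition \ref{def}. Every such solution satisfies
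\[
\frac M4\le J\le M,\qquad0<f(z,v)\le C(\alpha,M)\,e^{-z-|v|^2/2}\quad\text{on }\Omega .
\]
\end{theo}

\begin{proof}
The bounds follow from Lemma \ref{bal}, Proposition \ref{max} and $f\ge J\W(f)$. For existence, let $\mathcal C$ be the cone of nonnegative functions in $\X_{1/2}$, and define
\[
\Phi(t,F)=J(t,F)\,\W(F)+\G(F),\qquad J(t,F)=\frac{\big(tM-\|\G(F)\|_{L^1(\Omega)}\big)_+}{\|\W(F)\|_{L^1(\Omega)}} .
\]
We check the hypotheses of Lemma \ref{LS}.

\textit{Step 1: a property of $\T$.} Consider a family of continuous functions $S$ which, on each compact subset of $\Omega$, is uniformly bounded and is equicontinuous in $v$, uniformly in $z$. We claim that the functions $\T S$ are equicontinuous in $(z,v)$ on compact sets.

Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ on $[-\delta,\delta]$ and to $1$ outside $[-2\delta,2\delta]$. Replacing $S$ by $S_\delta=\chi(v_3)S$ changes $\T S$ by $O(\delta)$ on compact sets. With $w=\sqrt{2(h-y)}$,
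\[
\T S_\delta(z,v)=\int_0^{h-(v_3)_+^2/2}\frac{S_\delta(y,v_\pa,w)}w\dd y+\int_{h-(v_3)_-^2/2}^h\frac{S_\delta(y,v_\pa,-w)}w\dd y .
\]
The integrands are bounded and are equicontinuous in $(h,v_\pa)$, uniformly in $y$. The limits of integration are continuous. This proves the claim.

\textit{Step 2: compactness and continuity.} Let $F$ range over a bounded subset of $\mathcal C$. The functions $\nu_F$ are locally uniformly bounded and uniformly Lipschitz in $v$. By Step 1, the functions $N_F$ are locally uniformly bounded and equicontinuous. By Proposition \ref{equi}, Step 1 also applies to $e^{N_F}\Q^+(F,F)$. Hence the functions $\W(F)$ and $\G(F)$ are equicontinuous on compact sets. By \eqref{drop} and \eqref{g2},
\begin{equation}\label{tail}
e^{H/2}\W(F)\le e^{-H/2},\qquad e^{H/2}\G(F)\le C\|F\|_{1/2}^2\,(1+H)^{-1/2}.
\end{equation}
By the Arzel\`a--Ascoli theorem, both families are relatively compact in $\X_{1/2}$.

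If $F_n\to F$ in $\mathcal C$, then $\W(F_n)\to\W(F)$ and $\G(F_n)\to\G(F)$ pointwise by dominated convergence, and therefore in $\X_{1/2}$ by compactness. Finally, $\|\W(F)\|_{L^1}$ is bounded away from zero on bounded sets. So $\Phi$ is continuous and maps bounded sets to relatively compact sets.

\textit{Step 3: the fixed points.} A fixed point $F$ of $\Phi(t,\cdot)$ is a steady state with $J=J(t,F)$. If $J>0$, the definition of $J(t,F)$ shows that its mass is $tM$. If $J=0$, then $F=0$ by Lemma \ref{bal}; hence $\G(F)=0$ and $t=0$. In both cases the mass is $tM$.

Proposition \ref{max} with $M_0=M$ now gives hypothesis i). The only fixed point of $\Phi(0,\cdot)=\G$ is $0$, and \eqref{tail} completes hypothesis ii). Lemma \ref{LS} provides a steady state of mass $M$.
\end{proof}

\section{Temperature and density profiles}

Let $f$ be any steady state of mass $M>0$. Its mean velocity vanishes, so its temperature is
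\[
\Theta(z)=\frac1{3\rho(z)}\int|v|^2f(z,v)\dd v .
\]

\subsection{Temperature inversion}
Only fast grains reach a great height, an effect known in plasma physics as velocity filtration \cite{Sc}. We show that most of these grains have had no collision since they left the wall.

\begin{theo}[\nm{Behaviour at high altitude}]\label{high}
There are constants $b$ and $C$, depending on $f$, such that for $z\ge1$,
\begin{equation}\label{exp}
f(z,v)=\frac{Je^{-M}}{2\pi}\,e^{-z-|v|^2/2}\Big(1+\frac{b-\frac M4|v_\pa|^2+\varepsilon(z,v)}{z}\Big),
\end{equation}
where $|\varepsilon(z,v)|\le C(1+|v|)^4$, and $\varepsilon(z,v)\to0$ as $z\to\infty$ for each $v$. Consequently,
\begin{equation}\label{rt}
\rho(z)\sim\sqrt{2\pi}\,Je^{-M}e^{-z},\qquad\Theta(z)=1-\frac M{3z}+o\Big(\frac1z\Big).
\end{equation}
In particular, $\Theta(z)<\Theta(2z)<1$ for all large $z$.
\end{theo}

\begin{proof}
Put $N=N_f$, $\psi=\frac{2\pi}Je^Hf$ and $S=\frac{2\pi}Je^H\Q^+(f,f)$. Then \eqref{mild} reads
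\[
\psi=e^{-N}+U,\qquad U=e^{-N}\T(e^NS).
\]
By Proposition \ref{max} and \eqref{g2},
\begin{equation}\label{bds}
\psi\le C,\qquad\nu_f\le Ce^{-z}(1+|v|),\qquad S\le\frac{Ce^{-z}}{1+|v|},\qquad0\le U\le\frac C{1+h}.
\end{equation}
We split the flight that ends at $(z,v)$ at the height $z/2$. The upper part lasts at most $2\sqrt{2h}$, so it contributes at most $Ce^{-z/2}(1+H)$ to $N$ and to $U$. The lower part crosses each height $y\in[0,z/2]$ once, with velocity $(v_\pa,w_y)$, where
\[
w_y=\sqrt{2(h-y)}\ge\sqrt z,\qquad\frac1{w_y^2}=\frac1{2z}+O\Big(\frac{y+v_3^2}{z^2}\Big).
\]

\textit{Step 1: the loss term.} For all $x\in\R^3$,
\[
\big|(x_\pa,1+x_3)\big|=1+x_3+\tfrac12|x_\pa|^2+O(|x|^3).
\]
Apply this with $x=((v_\pa,0)-v_*)/w$, and use $\int v_*f\dd v_*=0$. With $P(y)=\int|v_\pa|^2f(y,v)\dd v$, we get for all $w>0$
\begin{equation}\label{nu}
\frac{\nu_f(y,v_\pa,w)}w=\rho(y)+\frac{\rho(y)|v_\pa|^2+P(y)}{2w^2}+O\Big(\frac{e^{-y}(1+|v_\pa|)^3}{w^3}\Big).
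\end{equation}
Take $w=w_y$ and integrate over $0\le y\le z/2$. Uniformly in $v$ and $z\ge1$,
\[
N(z,v)=M+\frac1{4z}\Big(M|v_\pa|^2+\int_0^\infty P\dd y\Big)+O\big((1+|v|)^4z^{-3/2}\big).
\]
Since $N\ge0$, the function $z(e^{M-N}-1)$ is bounded in absolute value by $C(1+|v|)^4$. It tends to $-\frac14(M|v_\pa|^2+\int_0^\infty P\dd y)$ as $z\to\infty$.

Next fix $y$, and let $u_3\to+\infty$ with $u_\pa$ bounded. Integrating \eqref{nu} over the heights below $y$, and using the bound on $U$ in \eqref{bds}, we find
\begin{equation}\label{lim}
N(y,u)\to\mu(y):=\int_0^y\rho\dd x,\qquad\psi(y,u)\to e^{-\mu(y)} .
\end{equation}

\textit{Step 2: the gain term.} Fix $y$ and $v_\pa$, and let $u=(v_\pa,w)$ and $q=u-v_*$. Write $\omega=t|q|^{-2}q+\sqrt{1-t^2/|q|^2}\,n$, where $|t|\le|q|$ and $n$ lies on the unit circle orthogonal to $q$. Then $\mathrm d\omega=|q|^{-1}\mathrm dt\dd n$, and \eqref{om} gives
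\[
wS(y,u)=c_\alpha\int f(y,v_*)\iint_{|t|\le|q|}\frac{w|t|}{|q|}\,\psi(y,u+\lambda t\omega)\,e^{-\lambda t\,v_*\cdot\omega-\lambda(2+\lambda)t^2/2}\dd t\dd n\dd v_* .
\]
We have $w|t|/|q|\le|t|+|v_*|$, because $w\le|q|+|v_*|$. By \eqref{quad}, the exponential is at most $e^{\kappa E_*-ct^2/2}$, while $f(y,v_*)\le Ce^{-E_*}$. So dominated convergence applies as $w\to\infty$. In this limit $w/|q|\to1$, and the circle orthogonal to $q$ tends to the horizontal unit circle $\mathbb S^1$. By \eqref{lim}, $wS(y,v_\pa,w)\to e^{-\mu(y)}\gamma(y)$, where
\[
\gamma(y)=c_\alpha\int f(y,v_*)\int_{\mathbb S^1}\int_\R|t|\,e^{-\lambda t\,v_*\cdot n-\lambda(2+\lambda)t^2/2}\dd t\dd n\dd v_* .
\]
This function does not depend on $v_\pa$. Now, for fixed $v$,
\[
zU(z,v)=\int_0^{z/2}\frac z{w_y^2}\;w_yS(y,v_\pa,w_y)\;e^{N(y,v_\pa,w_y)-N(z,v)}\dd y+o(1).
\]
The last exponential is at most $1$, so the integrand is at most $Ce^{-y}$ by \eqref{bds}. By \eqref{lim} and Step 1, it tends to $\frac12e^{-M}\gamma(y)$. Hence $ze^MU\to\frac12\int_0^\infty\gamma\dd y$. Also, $zU$ is bounded by \eqref{bds}.

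\textit{Step 3: conclusion.} Steps 1 and 2 prove \eqref{exp} with $b=\int_0^\infty(\frac12\gamma-\frac14P)\dd y$. We integrate \eqref{exp} against $1$ and $|v|^2$, using dominated convergence. Under the standard Gaussian law on $\R^3$, the covariance of $|v|^2$ and $|v_\pa|^2$ is $4$. Therefore $3\Theta(z)=3-M/z+o(1/z)$, and \eqref{rt} follows.
\end{proof}

\begin{rem}
Although $\alpha$ does not appear in the expansion of $\Theta$, the assumption $\alpha<1$ is necessary. For $\alpha=1$ the isothermal atmosphere $\frac J{2\pi}e^{-H}$ is a solution, and its gain and loss terms cancel exactly. For $\alpha<1$, the gain term is smaller than the loss term by a factor of order $w^{-2}$ for grains that rise with a large speed $w$.
\end{rem}

\subsection{Density inversion}

\begin{theo}[\nm{A dense cold layer above the wall}]\label{dense}
There is an absolute constant $C$ with the following property. If $M>2$, there are heights $0\le z_1<z_2$ such that
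\[
\rho(z_1)\le CM^{5/2},\qquad\Theta(z_1)\ge\frac1{CM^{3/2}},\qquad\rho(z_2)\ge\frac{(1-\alpha^2)^2M^3}C,\qquad\Theta(z_2)\le\frac C{(1-\alpha^2)^2M^2}.
\]
In particular, if $M(1-\alpha^2)^4$ exceeds an absolute constant, then $\rho$ has a local maximum and $\Theta$ has a local minimum in $(z_1,\infty)$.
\end{theo}

\begin{proof}
All constants in this proof are absolute. By \eqref{b1}, $3\rho\Theta\ge m$. Define $z_0$ by $m(z_0)=M-1$. Inequality \eqref{p1} with $s=\frac15$ and $a=0$ gives
\[
\sup_{[0,z_0]}B_{1/5}+\int_0^{z_0}\!\!\int|v_3|^{-4/5}f\dd v\dd z\le CM .
\]
By H\"older's inequality, $\rho^{5/3}\le B_{1/5}^{2/3}\int|v_3|^{-4/5}f\dd v$. Hence $\int_0^{z_0}\rho^{5/3}\dd z\le CM^{5/3}$. Since $\int_0^{z_0}\rho\dd z=1$, there is $z_1\le z_0$ with $\rho(z_1)\le CM^{5/2}$. The bound on $\Theta(z_1)$ follows from $m(z_1)\ge M/2$.

The layer where $M/4\le m\le M/2$ lies above $z_0$ and has mass $M/4$. In this layer, \eqref{jen} and Jensen's inequality give
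\[
Y_3\ge\rho^2(3\Theta)^{3/2}\ge\frac M4\,\rho\,(3\Theta)^{1/2}.
\]
By \eqref{b1}, the layer contains a point $z_2$ with $(M/4)^2(3\Theta(z_2))^{1/2}\le32M/(1-\alpha^2)$. This is the bound on $\Theta(z_2)$, and the bound on $\rho(z_2)$ follows from $3\rho\Theta\ge M/4$.

If $M(1-\alpha^2)^4$ is large, then $\rho(z_2)>\rho(z_1)$ and $\Theta(z_2)<\min(\Theta(z_1),1)$. The last assertion follows because $\rho$ and $\Theta$ are continuous and tend to $0$ and $1$ at infinity, by Theorem \ref{high}.
\end{proof}

\end{document}
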